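\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rank}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{Assumption}[theo]{Assumption}

\begin{document}

\title{Microscopic derivation of the nonlinear equations\\ of fracton hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Summary:} We derive the subdiffusive equations of fracton hydrodynamics from non-gradient Ginzburg--Landau lattice dynamics, in every dimension and for conservation laws of every order. For a quadratic potential we prove convergence to the smooth solution under an arbitrary finite difference conservation law, including multipole and subsystem symmetries. For a uniformly convex potential and an elliptic conservation law we prove that all limit points are weak solutions. The analytic core is an extension of Varadhan's decomposition of stationary vector fields to these conservation laws, proved without a spectral gap.

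\medskip
{\bf 2020 AMS-classification:} 60K35, 82C22, 60H10, 35K30.

\medskip

\section{Introduction}

This paper concerns the derivation, from a stochastic lattice dynamics, of the equation
\begin{equation}\label{PDE}
\left\{\begin{array}{rcl}
\partial_t\rho&=&-\,b^*\big(\sigma(\rho)\,b\lambda(\rho)\big),\quad t\in[0,T],\\
\rho(0,\cdot)&=&\rho_0,
\end{array}\right.
\end{equation}
on the unit torus $\T^d$. Here $b=(b_1,\dots,b_m)$ is a vector of homogeneous differential operators of order $n$ with constant coefficients, $\lambda$ is the chemical potential, and the matrix $\sigma$ is the mobility. The integers $d,n,m\ge1$ are arbitrary.

A configuration is an element $\phi$ of $\R^{\Z^d}$, and $(\tau_x\phi)_y=\phi_{x+y}$. Let $\C$ be the space of smooth functions of finitely many coordinates which are bounded together with all their derivatives. The microscopic data $B,V,a$ will always satisfy the following.

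\begin{Assumption}\label{A}
\begin{itemize}
\item $(Bw)_x=\sum_y v(y)w_{x+y}$, where $v:\Z^d\to\R^m$ has finite support and $\sum_yv(y)P(y)=0$ for all polynomials $P$ of degree less than $n$. The operator $b=\frac1{n!}\sum_yv(y)(y\cdot\nabla)^n$ is not zero.
\item $V\in C^\infty(\R)$, $V''\ge c_0>0$, and $V^{(j)}$ is bounded for each $j\ge2$.
\item $a$ is a symmetric $m\times m$ matrix with entries in $\C$, and $a\ge c_0$.
\end{itemize}
\end{Assumption}

\begin{defi}\label{Dnd}
Let $\hat B(k)=\sum_yv(y)e^{ik\cdot y}$. We call $B$ {\bf non-degenerate} if $|\hat B(k)|\ge c|k|^n$ on $[-\pi,\pi]^d$ for some $c>0$.
\end{defi}

\begin{rem}\label{Rex}
The dynamics will conserve $\sum_xw_x\phi_x$ whenever $Bw=0$. The main examples are the following, with $\nabla_j$ the lattice derivatives.
\begin{enumerate}
\item $B=(\nabla^\alpha)_{|\alpha|=n}$ is non-degenerate. All multipole moments of order less than $n$ are locally conserved. For $n=2$ these are the charge and the dipole moment.
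\item The lattice Laplacian is non-degenerate. All harmonic moments are locally conserved.
\item $B=\nabla_1\nabla_2$ in $d=2$ is degenerate. The charge of every row and every column is conserved. This is the basic example of a subsystem symmetry.
\end{enumerate}
\end{rem}

Transport under such constraints is known as fracton hydrodynamics. Gromov, Lucas and Nandkishore \cite{GLN} predicted that it is governed by the linearization of \eqref{PDE}, so that a system of size $N$ relaxes in a time of order $N^{2n}$; see also \cite{IVN,FSTPK}. Fourth order relaxation has been observed in tilted optical lattices \cite{GS}. Nonlinear equations of the form \eqref{PDE} were obtained by formal expansions in \cite{HLR} for multipole symmetries and in \cite{MR} for subsystem symmetries. They are also the starting point of the fluctuation theory in \cite{LBKP}.

The rigorous theory is classical for $n=1$. Gradient Ginzburg--Landau models were treated in \cite{GPV,Yau}. The non-gradient method is due to Varadhan \cite{Var} and Quastel \cite{Qua}; see \cite{KL}, and \cite{FUY} for its relative entropy version. It rests on a characterization of stationary closed forms, whose usual proof needs a sharp spectral gap estimate; a general version is in \cite{BS}. Fourth order equations were derived from models of gradient type in \cite{BLO,Nis}.

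The work closest to ours is that of Savu \cite{Sa1,Sa2}, who carried out Varadhan's method for $d=1$, $B=\Delta$ and Gaussian equilibrium measures. We know of no non-gradient result with $n\ge2$ and $d\ge2$, or with $n\ge3$. Nor do we know of a nonlinear hydrodynamic limit under a subsystem symmetry, where the number of conserved quantities grows with $N$.

We now describe the dynamics. Write $\partial_y=\partial/\partial\phi_y$. For $e=(x,i)$, $1\le i\le m$, put
\[
\D_e=\sum_yv_i(y)\,\partial_{x+y},\qquad \D_e^*=-\D_e+(BV'(\phi))_e .
\]
For a field $U=(U_e)$ let $\D^*U=\sum_e\D_e^*U_e$ and $(aU)_x=a(\tau_x\phi)U_x$. On the discrete torus $\T_N^d=(\Z/N\Z)^d$ we consider the diffusion $(\phi_t)$ with generator
\begin{equation}\label{gen}
N^{2n}L,\qquad LF=-\D^*(a\,\D F).
\end{equation}
Its coefficients are smooth with linear growth, so it is well defined. Let $\nu_\rho$ be the product measure with marginals proportional to $e^{\lambda(\rho)\phi_x-V(\phi_x)}$, where $\lambda(\rho)$ is chosen so that the mean is $\rho$. The operator $\D_e^*$ is the adjoint of $\D_e$ in every $L^2(\nu_\rho)$, so all these measures are reversible. The mobility is the symmetric matrix given by
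\begin{equation}\label{sigma}
\xi\cdot\sigma(\rho)\xi=\inf_{F\in\C}\int\big(\xi+\overline{\D F}\big)\cdot a\,\big(\xi+\overline{\D F}\big)\,d\nu_\rho,
\qquad \overline{\D F}=\sum_y\D_0(F\circ\tau_y).
\end{equation}

Our aim is to show that the empirical density $\pi^N_t=N^{-d}\sum_x\phi_{t,x}\,\delta_{x/N}$ follows \eqref{PDE} with this mobility. The results are as follows.

\begin{enumerate}
\item For every $B$, each square integrable stationary field is the orthogonal sum of a constant, a limit of gradients and a limit of local divergence free fields; see Theorem \ref{Hodge}.
\item Let $V$ be quadratic and $B$ arbitrary. Then $\sigma$ is smooth and \eqref{PDE} has a unique local smooth solution, which is global for data near a constant; see Proposition \ref{Psmooth}. Started in local equilibrium, the system converges to this solution for as long as it exists; see Theorem \ref{T2}. This covers all the examples of Remark \ref{Rex}, with no smallness condition on $a$.
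\item Let $V$ be as in Assumption \ref{A} and $B$ non-degenerate. Then on any time interval every limit point of $\pi^N$ is a weak solution of \eqref{PDE}; see Theorem \ref{T1}. At small amplitude all weak solutions follow the linear equation of \cite{GLN}; see Proposition \ref{Pweak}.
\end{enumerate}

Three questions are not settled here. For non-quadratic $V$ we prove that $\sigma$ is continuous but not that it is Lipschitz, so convergence of the whole sequence in item 3 is conditional. We treat degenerate $B$ only for quadratic $V$. Finally, our spins are real valued, and lattice gases such as those of \cite{FSTPK,HLR,MR} are not covered.

Section 2 collects preliminary estimates. Section 3 contains the decomposition theorem and its consequences for $\sigma$ and for \eqref{PDE}. Section 4 proves the hydrodynamic limit, first for non-degenerate and then for possibly degenerate $B$.

\section{Preliminaries}

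We write $E_\rho$ and $\|\cdot\|_\rho$ for the expectation and the $L^2$ norm under $\nu_\rho$, and $\nu$ for $\nu_0$ on $\T^d_N$. The variance of a marginal lies in $[1/\sup V'',1/c_0]$. Hence $\lambda$ is smooth, increasing and bi-Lipschitz. Also $E_\rho V'(\phi_0)=\lambda(\rho)$.

For fields on $\T^d_N$, the product $U\cdot U'$ and the norm $|U|$ include the sum over all sites. We identify a function $G$ on $\T^d$ with the field $G(x/N)$. For smooth $G$, Taylor's formula gives $N^nBG=bG+O(1/N)$, and likewise for $B^*$ and $b^*$.

Let $\mu_t$ be the law of $\phi_t$. Expectations on path space are denoted by $\E$, and by $\E_\nu$ for the stationary process. We use the entropy inequality $\int X\,d\mu\le H(\mu|\nu)+\log\int e^Xd\nu$, where $H$ is the relative entropy. In the next two lemmas we assume
\begin{equation}\label{ent0}
H(\mu_0|\nu)\le C_0N^d .
\end{equation}

\begin{lemma}\label{Lent}
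Let $W=W_t=N^n\D\log(d\mu_t/d\nu)$. Then for $t_1\ge0$
\begin{equation}\label{diss}
H(\mu_{t_1}|\nu)+\int_0^{t_1}\E[W\cdot aW]\,dt\le H(\mu_0|\nu),\qquad \E|\phi_{t_1}|^2\le CN^d .
\end{equation}
For a.e.\ $t$ and every smooth Lipschitz field $U$,
\begin{equation}\label{ibp}
N^n\,\E[\D^*U(\phi_t)]=\E[U\cdot W].
\end{equation}
If $\Phi(t,\phi)$ is smooth, $\partial\Phi$ and $\partial^2\Phi$ are bounded, and $\partial_t\Phi$ has linear growth, then
\begin{equation}\label{ito}
\frac{d}{dt}\E\,\Phi(t,\phi_t)=\E\big[\partial_t\Phi-N^n\D\Phi\cdot aW\big]\quad\text{for a.e. }t.
\end{equation}
\end{lemma}

\begin{proof}
On each translate of the range of $B^*$, the process is a reversible, uniformly elliptic diffusion with smooth coefficients. The vector fields $\D_e$ are tangent to these translates. The first bound in \eqref{diss} is therefore the standard entropy production inequality; see \cite{GPV} or \cite[Chapter 5]{KL}. The second follows from the first and the entropy inequality. Integration by parts gives \eqref{ibp}. It\^o's formula and \eqref{ibp} with $U=a\D\Phi$ give \eqref{ito}.
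\end{proof}

\begin{lemma}\label{Lexp}
Let $U,U^1,\dots,U^l$ be fields which are piecewise constant in $t$, and smooth and bounded with bounded gradient in $\phi$. Then
\begin{gather}
\E_\nu\exp\int_0^T\big(N^n\D^*U-c_0^{-1}|U|^2\big)dt\le1,\label{FK}\\
\E\max_{j\le l}\int_0^T\big(N^n\D^*U^j-c_0^{-1}|U^j|^2\big)dt\le C_0N^d+\log l,\label{max}\\
\E\Big|N^{n-d}\int_0^T\D^*U\,dt\Big|\le C\Big(N^{-d}\,\E\int_0^T|U|^2dt\Big)^{1/2}.\label{div}
\end{gather}
\end{lemma}

\begin{proof}
For $f$ in the domain of the Dirichlet form,
\[
N^n\!\int f^2\,\D^*U\,d\nu=2N^n\!\int f\,U\cdot\D f\,d\nu\le\int\big(c_0^{-1}|U|^2f^2+N^{2n}\D f\cdot a\D f\big)d\nu .
\]
So the Feynman--Kac semigroup whose potential is the integrand of \eqref{FK}, truncated from above, is a contraction of $L^2(\nu)$. The Markov property and monotone convergence give \eqref{FK}.

The relative entropy of the two laws on path space equals $H(\mu_0|\nu)$. Hence the entropy inequality gives \eqref{max}. To get \eqref{div}, apply \eqref{max} to $\pm\gamma U$ and optimize over $\gamma>0$.
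\end{proof}

The last lemma concerns the infinite lattice.

\begin{lemma}\label{Lsa}
The operator $L_0=-\sum_e\D_e^*\D_e$ with domain $\C$ is essentially self-adjoint in $L^2(\nu_\rho)$.
\end{lemma}

\begin{proof}
Since $L_0$ is symmetric and non-positive, it suffices to show that $(\beta-L_0)\C$ is dense for one $\beta>0$. Let $L^l$ be the part of the sum with $|x|\le l$, and let $P^l_t$ be its semigroup. The corresponding diffusion has additive noise and drift $-MV'(\phi)$, where $M=B^*1_{\{|x|\le l\}}B$.

The matrix $M$ is bounded on $\ell^\infty$ and for the norm $\sup_xe^{|x-y|}|z_x|$, uniformly in $l$ and $y$. The derivatives $z=\partial_y\phi_t$, $z'=\partial_{y'}\phi_t$ and $w=\partial_y\partial_{y'}\phi_t$ of the flow satisfy
\[
\dot z=-M(V''z),\qquad \dot w=-M(V''w+V'''zz').
\]
By Gronwall's lemma, for $g\in\C$,
\[
|\partial_yP^l_tg|+|\partial_y\partial_{y'}P^l_tg|\le C_g\,e^{Ct-|y|},
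\]
where $C$ does not depend on $g$ or $l$. Take $\beta>C$ and $u_l=\int_0^le^{-\beta t}P^l_tg\,dt$, which belongs to $\C$. Then $(\beta-L^l)u_l=g-e^{-\beta l}P^l_lg$, and
\[
\|(L_0-L^l)u_l\|_\rho\le C_g'\sum_{|x|>l}e^{-|x|}.
\]
Hence $(\beta-L_0)u_l\to g$.
\end{proof}

\section{A higher order equation with variational mobility}

For a field $U=(U_x)_{x\in\Z^d}$ with finitely many non-zero components we set $\overline U=\sum_xU_x\circ\tau_{-x}$. This agrees with the notation $\overline{\D F}$ in \eqref{sigma}.

\begin{defi}
A {\bf cycle} is a field $S$ with finitely many non-zero components, all in $\C$, such that $\D^*S=0$ and $E_\rho S_e=0$ for all $e$ and $\rho$. We denote by ${\cal P}_\rho$ and ${\cal S}_\rho$ the closures in $L^2(\nu_\rho;\R^m)$ of $\{\overline{\D F}:F\in\C\}$ and $\{\overline S: S\text{ a cycle}\}$.
\end{defi}

\begin{theo}\label{Hodge}
For every $\rho\in\R$ there is an orthogonal decomposition
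\[
L^2(\nu_\rho;\R^m)=\R^m\oplus{\cal P}_\rho\oplus{\cal S}_\rho .
\]
\end{theo}

\begin{rem}
The commutation identity \eqref{Boch} below is the one behind the Helffer--Sj\"ostrand representation \cite{HS}; see \cite{BG} for conservative dynamics.

Its last term has a sign for the following reason. If $\dot u=-B(cB^*u)$, then $z=B^*u$ solves $\dot z=-B^*B(cz)$, and $\frac12\frac d{dt}|u|^2=-\sum_xc_xz_x^2$. This requires $c\ge0$ but no regularity of $c$, and it will be applied to the rough coefficient $c_x=V''(\phi_x)$. For $B=\nabla$ it is the negative Sobolev norm estimate used in the uniqueness theorems of Brezis and Crandall \cite{BC} and of Blanchard, R\"ockner and Russo \cite{BRR}.
\end{rem}

\begin{proof}[Proof (of Theorem \ref{Hodge})]
We have $E_\rho\overline S=0$ by definition, and $E_\rho\overline{\D F}=0$ because $\sum_yv(y)=0$. By translation invariance and $\D^*S=0$,
\[
E_\rho[\overline S\cdot\overline{\D F}]=\sum_yE_\rho[S\cdot\D(F\circ\tau_y)]=0 .
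\]
So the three spaces are orthogonal. Let $\omega$ be orthogonal to ${\cal P}_\rho$ and ${\cal S}_\rho$. We must show that $\omega$ is constant.

\begin{enumerate}
\item Let $u\in\C^m$. Let $U$ be the field with $U_0=u$ and $U_x=0$ for $x\ne0$, and put
\[
F=\D^*U,\qquad \Theta_{ef}=\D_fU_e-\D_eU_f,\qquad S_e=\sum_f\D_f^*\Theta_{ef}.
\]
The operators $\D_e^*$ commute with each other, and $[\D_e,\D_f^*]=(BV''B^*)_{ef}$. Therefore
\begin{equation}\label{Boch}
S+\D F=-L_0U+BV''B^*U .
\end{equation}

The functions $F$ and $S_e$ may grow linearly, so we truncate them. Let $\chi$ be a smooth, compactly supported function of the finitely many coordinates involved, equal to $1$ near $0$, and let $\chi_l=\chi(\cdot/l)$. Then $\chi_lF\in\C$. Since $\Theta$ is antisymmetric, the field $\sum_f\D_f^*(\chi_l\Theta_{ef})$ is a cycle. Dominated convergence as $l\to\infty$ gives $\overline{\D F}\in{\cal P}_\rho$ and $\overline S\in{\cal S}_\rho$.

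\item Put $\tilde u_x=u\circ\tau_x$ and $Qu=(BV''B^*\tilde u)_0$. Summing the translates of \eqref{Boch}, we find that $\omega$ is orthogonal to $-L_0u+Qu$ for every $u\in\C^m$. The operator $Q$ is bounded on $L^2(\nu_\rho;\R^m)$. It is symmetric and non-negative, because
\[
E_\rho[u'\cdot Qu]=E_\rho\big[V''(\phi_0)\,(B^*\tilde u')_0\,(B^*\tilde u)_0\big].
\]
Thus $L_0^*\omega=Q\omega$. By Lemma \ref{Lsa} there are $u_j\in\C^m$ with $u_j\to\omega$ and $L_0u_j\to Q\omega$. Then
\[
\sum_e\|\D_eu_j\|_\rho^2=-E_\rho[u_j\cdot L_0u_j]\longrightarrow-E_\rho[\omega\cdot Q\omega]\le0 .
\]
It follows that $E_\rho[\omega\,\D_e^*g]=0$ for all $e$ and all $g\in\C$.

\item Fix $g\in\C$. For finitely supported $w$ put
\[
\partial_w^*g=\sum_yw_y\big((V'(\phi_y)-\lambda(\rho))g-\partial_yg\big).
\]
The variables $V'(\phi_y)-\lambda(\rho)$ are independent and centred. Hence $w\mapsto\partial_w^*g$ is continuous from $\ell^2$ to $L^2(\nu_\rho)$.

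By step 2, $E_\rho[\omega\,\partial_w^*g]=0$ whenever $w$ is the image under $B^*$ of a finitely supported field. These $w$ are dense in $\ell^2$, since the trigonometric polynomial $\hat B$ vanishes only on a null set. So the identity holds for $w=\delta_y$, for every $y$. This says that the conditional expectation of $\omega$ given finitely many coordinates has zero distributional gradient, and is therefore constant. By martingale convergence, $\omega$ is constant.\qedhere
\end{enumerate}
\end{proof}

We will use the theorem in the following form.

\begin{prop}\label{Pcor}
The matrix $\sigma$ is continuous, bounded, and at least $c_0$.

Let $I$ be a compact interval and $0<\delta<1$. There are functions $F(\rho,\xi;\cdot)\in\C$ and cycles $S(\rho,\xi;\cdot)$ with the following properties. Each is a finite linear combination of fixed functions, respectively cycles, with coefficients $\theta_j(\rho)\xi_i$, where $\theta_j\in C_c^\infty(\R)$. The remainder
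\[
r(\rho,\xi;\cdot)=a\big(\xi+\overline{\D F}\big)-\sigma(\rho)\xi-\overline S
\]
and the corrector satisfy, for all $\rho$ and $\xi$,
\begin{equation}\label{rbound}
\|r(\rho,\xi;\cdot)\|_\rho\le C(\delta+1_{\{\rho\notin I\}})|\xi|,\qquad \|\overline{\D F}(\rho,\xi;\cdot)\|_\rho\le C|\xi| .
\end{equation}
The constant $C$ does not depend on $I$ or $\delta$.
\end{prop}

\begin{proof}
The bounds on $\sigma$ follow from Jensen's inequality and the choice $F=0$. Let $p_{\rho,\xi}\in{\cal P}_\rho$ be the minimizer in \eqref{sigma}. Then $a(\xi+p_{\rho,\xi})$ is orthogonal to ${\cal P}_\rho$ and has mean $\sigma(\rho)\xi$. By Theorem \ref{Hodge},
\[
a(\xi+p_{\rho,\xi})-\sigma(\rho)\xi\in{\cal S}_\rho .
\]
Hence for fixed $\rho,\xi$ there are $F$ and $S$ whose remainder $r$ satisfies $\|r\|_\rho<\delta$. Since $r\in\C^m$, we also have $\|r\|_{\rho'}<\delta$ for $\rho'$ near $\rho$. Orthogonality under $\nu_{\rho'}$ gives
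\[
E_{\rho'}\big[r\cdot(\xi'+p_{\rho',\xi'})\big]=\xi'\cdot\big(\sigma(\rho')-\sigma(\rho)\big)\xi .
\]
The left side is at most $C\delta|\xi'|$ in absolute value. So $\sigma$ is continuous.

Consequently every point of $I$ has a neighbourhood on which one pair $(F,S)$ for each basis vector $\xi$ gives a remainder of norm at most $2\delta$. Choose finitely many $\theta_j\ge0$ supported in such neighbourhoods, with $\sum\theta_j\le1$ and equality on $I$. Combine the pairs with weights $\theta_j(\rho)\xi_i$. The new remainder is the same combination of the old ones, plus $(1-\sum\theta_j)(a-\sigma)\xi$. This proves the first bound in \eqref{rbound}.

For $p=\overline{\D F}$, orthogonality gives $E_\rho[p\cdot a(\xi+p)]=E_\rho[p\cdot r]$. The second bound follows from this and $a\ge c_0$.
\end{proof}

We turn to equation \eqref{PDE}. By quadratic $V$ we mean $V(\phi_0)=\phi_0^2/2$, so that $\lambda(\rho)=\rho$. The next result needs no ellipticity of $b$.

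\begin{prop}\label{Psmooth}
Let $V$ be quadratic. Then $\sigma$ is smooth with bounded derivatives. For each $\rho_0\in C^\infty(\T^d)$ there is $T>0$ such that \eqref{PDE} has a unique smooth solution on $[0,T]$. Fix an integer $s_0>n+d/2$. If $\rho_0$ is sufficiently close to a constant in $H^{s_0}$, then $T$ is arbitrary.
\end{prop}

\begin{proof}
The shift $\phi\mapsto\phi+\rho$ maps $\nu_0$ to $\nu_\rho$, preserves $\C$ and commutes with $\D$. So $\sigma(\rho)$ is given by \eqref{sigma} under $\nu_0$, with $a^\rho=a(\cdot+\rho)$ in place of $a$. Let $P$ be the projection on ${\cal P}_0$. The minimizer is $-(Pa^\rho P)^{-1}Pa^\rho\xi$, where the inverse is taken on ${\cal P}_0$ and has norm at most $1/c_0$. The map $\rho\mapsto a^\rho\in L^\infty$ is smooth with bounded derivatives, and hence so is $\sigma$.

For existence, consider the Fourier--Galerkin approximations. For an integer $s\ge n$, Moser's commutator estimate gives
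\begin{multline*}
\tfrac12\tfrac d{dt}\|\rho\|_{H^s}^2+c_0\|b\rho\|_{H^s}^2\\
\le C\|b\rho\|_{H^s}\big(\|\nabla\rho\|_{L^\infty}\|b\rho\|_{H^{s-1}}+\|\nabla\sigma(\rho)\|_{H^{s-1}}\|b\rho\|_{L^\infty}\big).
\end{multline*}
We have $\|b\rho\|_{H^{s-1}}\le\varepsilon\|b\rho\|_{H^s}+C_\varepsilon\|\rho\|_{H^n}$ by interpolation, and $\|\nabla\sigma(\rho)\|_{H^{s-1}}\le C(\|\rho\|_{L^\infty})\|\rho\|_{H^s}$. Therefore
\[
\tfrac d{dt}\|\rho\|^2_{H^s}\le C_s(\|\rho\|_{C^n})\,\|\rho\|^2_{H^s}.
\]
The case $s=s_0$ gives a time interval on which the $C^n$ norm stays bounded. All Sobolev norms are then bounded on that interval, and compactness gives a smooth solution. Uniqueness follows from the $L^2$ estimate for the difference of two solutions.

Finally, let $\rho_*$ be a constant. Since $H^{s_0}$ is an algebra,
\[
\tfrac12\tfrac d{dt}\|\rho-\rho_*\|_{H^{s_0}}^2\le\big(C\|\sigma(\rho)-\sigma(\rho_*)\|_{H^{s_0}}-c_0\big)\|b\rho\|_{H^{s_0}}^2 .
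\]
So $\|\rho-\rho_*\|_{H^{s_0}}$ is non-increasing if it is initially small, and the solution is global.
\end{proof}

\begin{defi}\label{Dweak}
Let $B$ be non-degenerate and $\rho_0\in L^2(\T^d)$. A {\bf weak solution} of \eqref{PDE} is a path $\rho$ of distributions with $\rho\in L^2([0,T]\times\T^d)$ and $\lambda(\rho)\in L^2(0,T;H^n)$, such that
\begin{equation}\label{weak}
\langle\rho_{t_1}-\rho_0,G\rangle+\int_0^{t_1}\big\langle bG,\sigma(\rho)\,b\lambda(\rho)\big\rangle\,dt=0
\end{equation}
for all smooth $G$ and all $t_1\le T$.
\end{defi}

\begin{prop}\label{Pweak}
Let $B$ be non-degenerate.
\begin{enumerate}
\item Suppose that $\sigma$ is locally Lipschitz, and that $\bar\rho$ is a weak solution for which $\bar\rho$, $\partial_t\bar\rho$ and $b\lambda(\bar\rho)$ are bounded. Then $\bar\rho$ is the only weak solution with its initial value.
\item Let $\rho^\varepsilon$ be any weak solutions with initial values $\rho_*+\varepsilon u_0$, where $\rho_*\in\R$ and $u_0\in L^2$. As $\varepsilon\to0$, $(\rho^\varepsilon-\rho_*)/\varepsilon$ converges weakly in $L^2$ to the solution of
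\[
\partial_tu=-\lambda'(\rho_*)\,b^*\sigma(\rho_*)\,bu,\qquad u(0)=u_0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $h'=\lambda$. A weak solution has $\partial_t\rho\in L^2(0,T;H^{-n})$. The chain rule for convex functionals, as in \cite[Lemma 1.5]{AL}, then gives for a.e.\ $t_1$
\begin{equation}\label{chain}
\int h(\rho_{t_1})+\int_0^{t_1}\big\langle b\lambda(\rho),\sigma(\rho)b\lambda(\rho)\big\rangle dt=\int h(\rho_0).
\end{equation}

1. Let $\rho$ be another weak solution and $w=\lambda(\rho)-\lambda(\bar\rho)$. The quantity
\[
{\cal H}=\int h(\rho)-h(\bar\rho)-\lambda(\bar\rho)(\rho-\bar\rho)
\]
is comparable to $\|\rho-\bar\rho\|^2_{L^2}$. By \eqref{chain} and the two equations,
\begin{align*}
{\cal H}'={}&-\langle bw,\sigma(\rho)bw\rangle-\big\langle bw,(\sigma(\rho)-\sigma(\bar\rho))\,b\lambda(\bar\rho)\big\rangle\\
&+\big\langle\partial_t\bar\rho,\,w-\lambda'(\bar\rho)(\rho-\bar\rho)\big\rangle\ \le\ C{\cal H}.
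\end{align*}
Hence ${\cal H}=0$.

2. Put $u^\varepsilon=(\rho^\varepsilon-\rho_*)/\varepsilon$ and $w^\varepsilon=(\lambda(\rho^\varepsilon)-\lambda(\rho_*))/\varepsilon$. By \eqref{chain} and conservation of mass, $u^\varepsilon$ and $bw^\varepsilon$ are bounded in $L^2$. Moreover $|w^\varepsilon-\lambda'(\rho_*)u^\varepsilon|\le C\varepsilon|u^\varepsilon|^2$, and $\sigma(\rho^\varepsilon)\to\sigma(\rho_*)$ boundedly in measure. We may therefore divide \eqref{weak} by $\varepsilon$ and pass to the limit. The limit equation has only one solution, by Fourier series.
\end{proof}

\section{The hydrodynamic limit}

\subsection{The non-degenerate case}

In this subsection $B$ is non-degenerate and \eqref{ent0} holds. We first establish local equilibrium.

By an observable we mean an element $g$ of $\C$, or one of the functions $\phi_0$ and $V'(\phi_0)$. We put $\tilde g(\rho)=E_\rho g$. The monotone coupling of the measures $\nu_\rho$ shows that $\tilde g$ is Lipschitz.

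Fix a real even Schwartz function $\kappa$ whose Fourier transform is supported in the unit ball and equals $1$ near $0$. For $\ell\ge1$ let
\[
(K_\ell w)_x=\sum_{y\in\Z^d}\ell^{-d}\kappa(y/\ell)\,w_{x+y}.
\]
By Poisson summation, $K_\ell$ has symbol $\hat\kappa(\ell k)$ on $[-\pi,\pi]^d$. We write $K_\ell g$ for $K_\ell$ applied to the field $g(\tau_x\phi)$.

\begin{lemma}\label{LE}
For every observable $g$,
\[
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\ \E\int_0^TN^{-d}\sum_x\big|(K_{\varepsilon N}g)_x-\tilde g((K_{\varepsilon N}\phi)_x)\big|\,dt=0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove the statement with $\varepsilon N$ replaced by an arbitrary sequence $\ell$ such that $\ell\to\infty$ and $\ell/N\to0$. Let $\bar E$ denote expectation for the pair $(\phi,W)$, taken at a uniform time and translated by a uniform site. Its law is translation invariant, \eqref{ibp} holds for it, and $\bar E|W_0|^2+\bar E\phi_0^2\le C$ by \eqref{diss}. Put
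\[
\ell'=\sqrt{\ell N},\qquad \Lambda=(K_{\ell'}V'(\phi))_0,\qquad Y=(K_\ell g)_0 .
\]

By non-degeneracy, $1-K_{\ell'}=MB$ for a Fourier multiplier $M$ of norm at most $C(\ell')^n$. Let $f$ be smooth, bounded and Lipschitz. Applying \eqref{ibp} to $U=fM^*\delta_x$ gives
\begin{equation}\label{stein}
\bar E\big[f\,((1-K_{\ell'})V')_x-((1-K_{\ell'})\partial f)_x\big]=N^{-n}\bar E[f\,(MW)_x]=O\big((\ell'/N)^n\big)\|f\|_\infty .
\end{equation}

Take $f=f_0(\tau_y\phi)\chi(\Lambda,Y)$ and $x=y+z$. Here $f_0\in\C$, $\chi\in C_c^\infty(\R^2)$ and $z$ are fixed, and $y=y_N=O(\ell)$. Then
\[
(K_{\ell'}\partial f)_x=O((\ell')^{-d}),\quad \partial_x\chi(\Lambda,Y)=O(\ell^{-d}),\quad \bar E|(K_{\ell'}V')_x-\Lambda|=O(\ell/\ell').
\]
By \eqref{stein} and the second moment bounds, every limit in law $(\phi,\Lambda,Y)$ of $(\tau_y\phi,\Lambda,Y)$ satisfies
\[
E\big[\big((V'(\phi_z)-\Lambda)f_0-\partial_zf_0\big)\chi(\Lambda,Y)\big]=0 .
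\]
So, conditionally on $(\Lambda,Y)$, each finite dimensional marginal $\mathfrak m$ of $\phi$ solves $\partial_z\mathfrak m=(\Lambda-V'(\phi_z))\mathfrak m$. The conditional law of $\phi$ is therefore $\nu_{\lambda^{-1}(\Lambda)}$.

Put $\hat g=\tilde g\circ\lambda^{-1}$. We have shown that $\bar E[(g(\tau_y\phi)-\hat g(\Lambda))\chi(\Lambda,Y)]\to0$, uniformly for $y/\ell$ in bounded sets. Summing against $\ell^{-d}\kappa(y/\ell)$ gives
\[
\bar E\big[(Y-\hat g(\Lambda))\chi(\Lambda,Y)\big]\to0 .
\]
Hence $Y=\hat g(\Lambda)$ in every limit, and $\bar E|Y-\hat g(\Lambda)|\to0$. The case $g=\phi_0$ says that $\bar E|(K_\ell\phi)_0-\lambda^{-1}(\Lambda)|\to0$. The two statements together prove the lemma.
\end{proof}

\begin{theo}\label{T1}
Let Assumption \ref{A} and \eqref{ent0} hold, and let $B$ be non-degenerate. Suppose that $\rho_0\in L^2(\T^d)$ and that $\langle\pi_0^N,G\rangle\to\langle\rho_0,G\rangle$ in probability for all smooth $G$. Then, for every $T$ and every $s>n+d/2$, the laws of $\pi^N$ are tight in $C([0,T];H^{-s})$. Every limit law is carried by weak solutions of \eqref{PDE}.
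\end{theo}

\begin{cor}
If in addition the hypotheses of Proposition \ref{Pweak}, item 1, hold with $\bar\rho_0=\rho_0$, then $\pi^N\to\bar\rho$ in probability. In particular this is so for quadratic $V$ and smooth $\rho_0$, for as long as the smooth solution exists.
\end{cor}

\begin{proof}[Proof (of Theorem \ref{T1})]
Fix a smooth $G$ and put $\xi=N^nBG$. By It\^o's formula,
\begin{equation}\label{X}
X_{t_1}:=\langle\pi^N_{t_1}-\pi^N_0,G\rangle=-N^{n-d}\int_0^{t_1}\D^*(a\xi)\,dt+M_{t_1},
\end{equation}
where $M$ is a martingale with $d\langle M\rangle_t\le CN^{-d}\|G\|_{C^n}^2dt$.

\begin{enumerate}
\item {\it Tightness.} By \eqref{FK} and the exponential martingale of $M$, for all real $\gamma$,
\[
\E_\nu e^{\gamma N^{d/2}(X_t-X_{t'})}\le e^{C\gamma^2\|G\|_{C^n}^2|t-t'|}.
\]
Let $[X]$ be the H\"older seminorm of order $1/3$. Chaining for processes with sub-Gaussian increments gives $\E_\nu\exp(cN^d[X]^2/\|G\|^2_{C^n})\le C$. By the entropy inequality, $\E[X]^2\le C\|G\|_{C^n}^2$. Summing over the Fourier basis bounds the second moment of $\pi^N$ in $C^{1/3}([0,T];H^{-s})$ for every $s>n+d/2$. Tightness follows.

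\item {\it Limits of observables.} Pass to a convergent subsequence. By Skorokhod's theorem we may assume $\pi^N\to\rho$ a.s.; note that $\pi^N$ determines $\phi$. By \eqref{diss}, $\rho$ is square integrable.

Put $R=K_{\varepsilon N}\phi$. This field is the restriction to the lattice of $\kappa_\varepsilon*\pi^N$, where $\kappa_\varepsilon=\varepsilon^{-d}\kappa(\cdot/\varepsilon)$. The latter converges uniformly, with all its space derivatives, to $\rho^\varepsilon=\kappa_\varepsilon*\rho$.

Let $\Psi$ be continuous. Insert $K_{\varepsilon N}$ in the sum below, apply Lemma \ref{LE}, and let $\varepsilon\to0$. We obtain, in probability,
\begin{equation}\label{obs}
\int_0^{t_1}N^{-d}\sum_x\Psi(t,x/N)\,g(\tau_x\phi_t)\,dt\longrightarrow\int_0^{t_1}\langle\Psi,\tilde g(\rho)\rangle\,dt .
\end{equation}
The space-time average of $|g(\tau_x\phi_t)|$ has bounded expectation. Hence \eqref{obs} remains true for random test functions which converge uniformly to a continuous limit.

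\item {\it Regularity.} Apply \eqref{max} to deterministic fields $\Xi^j(t,x/N)$ which are smooth in space and piecewise constant in time, with $\Xi^1=0$. By \eqref{obs} for $g=V'(\phi_0)$ and Fatou's lemma,
\[
\E\max_{j\le l}\int_0^T\big(\langle b^*\Xi^j,\lambda(\rho)\rangle-c_0^{-1}\|\Xi^j\|_{L^2}^2\big)dt\le C_0 .
\]
Taking a dense sequence of $\Xi^j$ shows that $b\lambda(\rho)\in L^2$ a.s. Since $b$ is elliptic, $\lambda(\rho)\in L^2(0,T;H^n)$.

\item {\it Replacement of the current.} Take $F,S,r$ from Proposition \ref{Pcor}. Choose a symmetric $\hat\sigma\in C_c^\infty$ with $|\hat\sigma-\sigma|\le\delta$ on $I$ and $|\hat\sigma|\le\sup|\sigma|$. Define
\begin{gather*}
\Phi=\sum_yF(R_y,\xi_y;\tau_y\phi),\qquad q_x=\sum_yS_{x-y}(R_y,\xi_y;\tau_y\phi),\\
U=a(\xi+\D\Phi)-\hat\sigma(R)\xi-q .
\end{gather*}
Then
\begin{equation}\label{split}
\D^*(a\xi)=\D^*U+L\Phi+\D^*q+\D^*(\hat\sigma(R)\xi).
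\end{equation}

Keep $\varepsilon,\delta,I$ fixed. We have $\D_eR_y=O(N^{-n-d})$ uniformly. Since $S$ is a cycle, only the derivatives of $R$ contribute to $\D^*q$. Hence
\[
\D^*q=O(N^{-n}),\qquad \D^*(\hat\sigma(R)\xi)=B^*(\hat\sigma(R)\xi)\cdot V'(\phi)+O(N^{-n}).
\]
Also $\Phi=O(N^d)$ and $\D_e\Phi=O(1)$. By It\^o's formula, the $L^2$ norm of $N^{n-d}\int_0^{t_1}L\Phi\,dt$ is $O(N^{-n}+N^{-d/2})$.

The components of $U$ are bounded uniformly in $N$. Put $\hat r=r+(\sigma-\hat\sigma)\xi$. By equicontinuity of $R$ and $\xi$,
\[
U_x=\hat r(R_x,\xi_x;\tau_x\phi)+o(1)
\]
uniformly, a.s. The function $|\hat r|^2$ is a finite sum of products of a continuous function of $(\rho,\xi)$ and an element of $\C$. So \eqref{obs} applies to it.

Now insert \eqref{split} into \eqref{X}, and use \eqref{div}, \eqref{obs}, step 3 and Fatou's lemma. This gives
\begin{multline*}
\E\Big|\langle\rho_{t_1}-\rho_0,G\rangle+\int_0^{t_1}\big\langle\hat\sigma(\rho^\varepsilon)\,bG,\,b\lambda(\rho)\big\rangle dt\Big|\\
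\le C\Big(\E\int_0^T\!\!\int_{\T^d}\|\hat r(\rho^\varepsilon,bG;\cdot)\|_\rho^2\Big)^{1/2}.
\end{multline*}
Let $\varepsilon\to0$. By \eqref{rbound}, the limit of the right side is at most $C_G(\delta^2+\E|\{\rho\notin I\}|)^{1/2}$. Then let $\delta\to0$ and $I\uparrow\R$. We obtain \eqref{weak} a.s., for the given $G$ and $t_1$. By density and continuity it holds a.s.\ for all $G$ and $t_1$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The degenerate case}

We now allow any $B$ satisfying Assumption \ref{A}. Lemma \ref{LE} may then fail. For $B=\nabla_1\nabla_2$, any product measure whose chemical potential has the form $f(x_1)+g(x_2)$ is stationary, however fast $f$ and $g$ oscillate. We therefore start from local equilibrium and use Yau's relative entropy method \cite{Yau}.

The proof conditions on all the slow Fourier modes and evaluates the correctors on the remaining ones. The use of a logarithmic Sobolev inequality for the conditioned measure is as in the two-scale method of \cite{GOVW}.

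For a profile $\rho$ on $\T^d$, let $\nu^N_\rho$ be the product of the Gaussian laws with mean $\rho(x/N)$ and variance $1$.

\begin{theo}\label{T2}
Let Assumption \ref{A} hold with $V$ quadratic, and let $\rho$ be a smooth solution of \eqref{PDE} on $[0,T]$. If $H(\mu_0|\nu^N_{\rho_0})=o(N^d)$, then
\[
\sup_{t\le T}H(\mu_t|\nu^N_{\rho_t})=o(N^d).
\]
In particular, for every $t\le T$, every continuous $G$ and every Lipschitz function $g$ of finitely many coordinates,
\[
N^{-d}\sum_xG(x/N)\,g(\tau_x\phi_t)\longrightarrow\int_{\T^d}G\,\tilde g(\rho_t)\quad\text{in }L^1 .
\]
\end{theo}

\begin{proof}
The second assertion follows from the first by Gaussian concentration and the entropy inequality. Put $H_t=H(\mu_t|\nu^N_{\rho_t})$, and
\[
\rho_x=\rho(t,x/N),\quad \sigma_x=\sigma(\rho_x),\quad \xi=N^nB\rho,\quad \psi=\phi-\rho,\quad Z=W-\xi .
\]
We have
\begin{equation}\label{Hrel}
H_t=H(\mu_t|\nu)-\E[\rho\cdot\phi]+\tfrac12|\rho|^2 .
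\end{equation}
Together with the entropy inequality, this shows that \eqref{ent0} holds.

Write $X\simeq Y$ if $\int_0^{t_1}\E[X-Y]\,dt=o(N^d)$ uniformly in $t_1\le T$. Call a field $w$ negligible if $|w|^2\simeq0$. By \eqref{diss}, the product of a negligible field with $Z$, with $aW$, or with a uniformly bounded field is $\simeq0$.

\begin{enumerate}
\item {\it The entropy balance.} Equation \eqref{PDE} gives $\partial_t\rho=-N^nB^*(\sigma\xi)+O(1/N)$. By \eqref{ibp}, $N^n\E[B\psi]=\E Z$. Hence $-\partial_t\rho\cdot\psi\simeq\sigma\xi\cdot Z$. Using \eqref{diss} and \eqref{ito} in \eqref{Hrel}, we obtain
\begin{equation}\label{bal}
H_{t_1}\le-\int_0^{t_1}\E\big[Z\cdot(aW-\sigma\xi)\big]dt+o(N^d).
\end{equation}

\item {\it The slow modes.} Let $\Pi$ be the orthogonal projection on the Fourier modes $k$ with $|\hat B(k)|\le AN^{-n}$. It acts componentwise on vector fields, and commutes with $B$ and $B^*$. The zero set of $\hat B$ is closed and null, so $\rk\Pi=o(N^d)$ for fixed $A$. We choose $A=A_N\to\infty$ so slowly that
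\[
A\rk\Pi=o(N^d),\qquad AN^{-n}\to0 .
\]
Put $u=\Pi\psi$ and $\phi'=\phi-u$.

Let $f=d\mu_t/d\nu^N_{\rho_t}$. Then $Z=N^n\D\log f$, and so $|(1-\Pi)\partial\log f|\le|Z|/A$. Consider the conditional law of $\psi-u$ given $u$. Its Fisher information with respect to the standard Gaussian law on the range of $1-\Pi$ is thus at most $A^{-2}\E[|Z|^2\,|\,u]$.

By the inequalities of Gross \cite{Gro} and Talagrand \cite{Tal}, the squared quadratic Wasserstein distance to a standard Gaussian law is at most this Fisher information. Couple optimally given $u$, and add an independent Gaussian vector in the range of $\Pi$. For a.e.\ $t$ this yields a standard Gaussian field $\zeta$, \emph{independent of $u$}, such that
\begin{equation}\label{coup}
\E|\phi'-\rho-\zeta|^2\le A^{-2}\E|Z|^2+\rk\Pi .
\end{equation}
Thus $\phi'-\rho-\zeta$ is negligible.

\item {\it The correctors.} Take $F,S,r$ from Proposition \ref{Pcor}, with $I$ containing the range of $\rho$. Put
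\[
p_x=\overline{\D F}(\rho_x,\xi_x;\tau_x\phi'),\qquad q_x=\overline S(\rho_x,\xi_x;\tau_x\phi'),\qquad r_x=r(\rho_x,\xi_x;\tau_x\phi').
\]
Define $p^0,q^0,r^0$ in the same way, with $\rho_x+\tau_x\zeta$ in place of $\tau_x\phi'$. By \eqref{coup}, the fields $p-p^0$, $q-q^0$ and $r-r^0$ are negligible. The configuration $\rho_x+\tau_x\zeta$ has locally the law $\nu_{\rho_x}$.

Let $\hat r=a(\xi+p)-\sigma\xi-q$, where $a$ is evaluated at $\phi$. Then $aW-\sigma\xi=a(Z-p)+q+\hat r$. Writing $Z=(Z-p)+p$ and using $a\ge c_0$, we get
\begin{equation}\label{square}
Z\cdot(aW-\sigma\xi)\ \ge\ -\frac{|\hat r|^2}{4c_0}-p\cdot(q+\sigma\xi)+p\cdot aW+q\cdot Z .
\end{equation}
By orthogonality, $\E[p^0_x\cdot(q^0_x+\sigma_x\xi_x)]=0$. So $p\cdot(q+\sigma\xi)\simeq0$. The next two steps treat the last two terms.

\item {\it The gradient term.} Let $\Phi=\sum_yF(\rho_y,\xi_y;\tau_y\phi')$, and let $\partial'$ be the gradient in $\phi'$. Then $\D\Phi=B(1-\Pi)\partial'\Phi$. We have $(B\partial'\Phi)_x=p_x+O(1/N)$ and $|B\Pi\partial'\Phi|\le CAN^{-n}N^{d/2}$. Hence $\D\Phi-p$ is negligible.

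Both $\Phi$ and $\partial_t\Phi$ are $O(N^d)$; for the latter we use $|\partial_t\phi'|=|\Pi\partial_t\rho|\le CN^{d/2}$. By \eqref{ito}, $\int_0^{t_1}\E[\D\Phi\cdot aW]dt=O(N^{d-n})$. Thus $p\cdot aW\simeq0$.

\item {\it The cycle term.} Let $\tilde q_x=\sum_yS_{x-y}(\rho_y,\xi_y;\tau_y\phi')$, which equals $q_x+O(1/N)$. Let $J$ be the Jacobian matrix of $\tilde q$ with respect to $\phi'$. Its operator norm is bounded uniformly in $N$. Since $S$ is a cycle,
\[
\tilde q\cdot B\phi'=\tr(B^*J).
\]
Apply \eqref{ibp} to $U=(1-\Pi)\tilde q$, whose Jacobian matrix with respect to $\phi$ is $(1-\Pi)J(1-\Pi)$. Since $(1-\Pi)\psi=\phi'-\rho$, we get
\begin{align*}
\E[U\cdot Z]&=N^n\,\E\big[\tilde q\cdot B(\phi'-\rho)-\tr((1-\Pi)B^*J)\big]\\
&=-\E[\tilde q\cdot\xi]+N^n\,\E\tr(\Pi B^*J).
\end{align*}
The last term is $O(A\rk\Pi)=o(N^d)$. Also $\tilde q\cdot\xi\simeq0$, because $\E q^0=0$. So $U\cdot Z\simeq0$.

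The field $q^0$ is centred and bounded, with finite range of dependence. Its covariance matrix therefore has bounded norm, and $\E|\Pi q^0|^2\le C\rk\Pi$. Hence $q-U$ is negligible, and $q\cdot Z\simeq0$.

\item {\it The remainder.} We have
\[
\hat r_x=r_x+\big(a(\tau_x\phi)-a(\tau_x\phi')\big)(\xi_x+p_x).
\]
Let $\eta_x=\min(1,\sum_yu_{x+y}^2)$, the sum being over the sites on which $a$ depends. Then $|a(\tau_x\phi)-a(\tau_x\phi')|^2\le C\eta_x$. Up to terms which are $\simeq0$,
\[
|\hat r|^2\le C|r^0|^2+C\sum_x\eta_x|\xi_x+p_x^0|^2 .
\]
Since $\zeta$ is independent of $u$, \eqref{rbound} bounds the expectation of the right side by $C\delta^2N^d+C\,\E|u|^2$. Here $C$ does not depend on $\delta$.

Under $\nu^N_{\rho_t}$, the vector $u$ is standard Gaussian in the range of $\Pi$. The entropy inequality gives $\E|u|^2\le4H_t+2\rk\Pi$.
\end{enumerate}

Inserting steps 3--6 into \eqref{bal}, we arrive at
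\[
H_{t_1}\le C\delta^2N^d+C\int_0^{t_1}H_t\,dt+o(N^d),
\]
where only the last term depends on the choice of $F$ and $S$. By Gronwall's lemma, $\limsup_NN^{-d}\sup_{t\le T}H_t\le C\delta^2e^{CT}$. Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
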